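\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\FF}{\mathbb{F}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\id}{\mathrm{id}}
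\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Calabi--Yau divisors with big normal bundle]{Gromov--Witten potentials of Calabi--Yau divisors with big normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove finite generation of the Gromov--Witten potentials, in all genera and all K\"ahler parameters, for a Calabi--Yau threefold with big normal bundle in a fourfold. The fourfold is arbitrary, except that it has no holomorphic $3$-forms and its divisors span $H^2$ of the threefold. When the classes with nonzero genus zero invariants span $H_2$, we construct a variety over $\QQ$ on which the quantum connection is algebraic and the BCOV Feynman rule holds with finite ambiguity.
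\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper extends the structure theorems for the higher genus Gromov--Witten invariants of the quintic \cite{CGL1,CGL2,GJR} to Calabi--Yau threefolds whose ambient space need not be Fano or a GIT quotient (Theorems \ref{thm:main} and \ref{thm:bcov}). As applications, we obtain finite generation for ample Calabi--Yau divisors in rationally connected fourfolds with arbitrary singularities off the divisor, and for many zero loci of vector bundles (Corollary \ref{cor:examples}).

We recall what mirror symmetry predicts. According to Bershadsky--Cecotti--Ooguri--Vafa (BCOV) \cite{BCOV}, the genus $g$ potential $F_g$ of a Calabi--Yau threefold is a Feynman sum of potentials of lower genus, plus a \emph{holomorphic ambiguity}. The ambiguity is a rational function with bounded poles on the moduli space of the mirror. It follows that all $F_g$ should lie in one finitely generated ring \cite{YY,AL}.

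The proofs for the quintic start from the moduli of $p$-fields of Chang--Li \cite{CL}. Chen--Janda--Webb \cite{CJW} showed that $p$-fields recover the virtual cycle of a complete intersection in any smooth ambient space, with a view to higher genus computations beyond GIT quotients. One may ask whether the predicted structure also survives in that generality. There one has no torus action on the ambient space, no mirror family, and no formula even in genus zero.

To our knowledge, the Feynman rule has been proved for the quintic and for three more hypersurfaces in weighted projective spaces \cite{Lei}. The conifold gap for these four is proved in \cite{CGYZ}, where the case of toric complete intersections is reported to be in progress. We remark that there are holomorphic anomaly equations for other special geometries, including \cite{LP,OP}.

The arguments of \cite{CGL1,CGL2,CGYZ} rest on a degree bound, which makes the invariants of a master space polynomial in the Novikov variable. No such bound is available to us. We use instead that these invariants are polynomial in the \emph{equivariant parameter}. A counting argument, modeled on Siegel's theorem on fields of meromorphic functions \cite{Si}, then produces the algebraic moduli space from the Gromov--Witten theory itself.

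\subsection{Main definition and result}\label{sec:defs}

Let $X$ be a smooth connected projective threefold with $K_X\cong\OO_X$ and $H^1(X,\OO_X)=0$. Let $H=H^{\mathrm{even}}(X,\QQ)$, with unit $\one$ and Poincar\'e pairing $\eta_X$, and let $D_1,\dots,D_r$ be a basis of $H^2$. Let $\Lambda$ be the ring of series $\sum a_\beta Q^\beta$ with $a_\beta\in\QQ$ and $\beta\in H_2(X,\ZZ)/\mathrm{tors}$ effective. Its fraction field $\LL$ has derivations $\theta_i$ with $\theta_iQ^\beta=(D_i\cdot\beta)Q^\beta$. Let $F_g=\sum N_{g,\beta}Q^\beta$ be the genus $g$ potential, with the usual logarithmic terms added for $g\le 1$.

The \emph{quantum connection} on $H\otimes\LL$ is $\nabla_{\theta_i}=\theta_i-D_i*$. It preserves the symplectic form $\langle a,b\rangle=\int_X\bar ab$, where $\bar a=(-1)^pa$ for $a\in H^{2p}$. Let $G\subset\mathrm{Sp}(H)$ be the stabilizer of the flag $H^{\le 2p}$. It has dimension $(3r^2+5r+4)/2$.

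Grade $H[z]$ by giving $z^kH^{2p}$ degree $k+p$. Each $\gamma\in G$ is the value at $z=1$ of a unique graded $z$-linear automorphism $\gamma(z)$ of $H[z]$. Define a scalar $\gamma_0$ by $\gamma\one=\gamma_0\one$, and define the \emph{propagator}
\[
V_\gamma=\frac{\eta_X^{-1}-(\gamma(z)\otimes\gamma(w))\,\eta_X^{-1}}{z+w}\in H[z]\otimes H[w].
\]
It is homogeneous of degree $2$.

\begin{definition}
A \emph{system of correlators} is a family $c=(c_{g,n})_{2g-2+n>0}$ of symmetric $n$-linear forms on $H[z]$, with values in a $\QQ$-algebra, such that $c_{g,n}$ vanishes outside total degree $n$. Its \emph{Feynman transform} by $\gamma\in G$ is
\begin{equation}\label{eq:feynman}
(\gamma^*c)_{g,n}(a_1,\dots,a_n)=\gamma_0^{-(2g-2+n)}\sum_\Gamma\frac1{|\Aut\Gamma|}\Big(\bigotimes_{v}c_{g_v,n_v}\Big)\Big(\bigotimes_i\gamma(z)a_i\otimes\bigotimes_eV_\gamma\Big).
\end{equation}
Here $\Gamma$ runs over stable graphs of genus $g$ with $n$ legs, with vertices $v$ and edges $e$.
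\end{definition}

This is Givental's action \cite{Gi01}, restricted to a finite-dimensional group. We have $(\gamma\sigma)^*=\sigma^*\gamma^*$, because $V_{\gamma\sigma}=V_\gamma+(\gamma\otimes\gamma)V_\sigma$. The ancestor invariants
\[
c^X_{g,n}(z^{k_1}a_1,\dots,z^{k_n}a_n)=\sum_\beta Q^\beta\int_{[\Mbar_{g,n}(X,\beta)]^\vir}\prod_i\bar\psi_i^{k_i}\mathrm{ev}_i^*a_i
\]
form a system of correlators, and $c^X_{g,n}(D_{i_1},\dots,D_{i_n})=\theta_{i_1}\cdots\theta_{i_n}F_g$.

We assume that $X$ is a divisor in a smooth connected projective fourfold $Y$ such that the following conditions hold:
\begin{enumerate}
\item The normal bundle $N=\OO_Y(X)|_X$ is big.
\item $H^0(Y,\Omega^3_Y)=0$.
\item The restriction $H^2(Y,\QQ)\to H^2(X,\QQ)$ is surjective.
\end{enumerate}

\begin{theorem}\label{thm:main}
The series $\theta_{i_1}\cdots\theta_{i_n}F_g$, for all $2g-2+n>0$, generate a finitely generated field of transcendence degree at most $(3r^2+7r+4)/2$ over $\QQ$. Furthermore, there is $\gamma\in G(\overline\LL)$ such that $\gamma^*c^X$ takes values in a finitely generated field of transcendence degree at most $r$.
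\end{theorem}

The first bound is the dimension of the moduli space of enhanced mirror threefolds in \cite{AMSY}. It is attained by the quintic \cite{Zu}. For a more precise result we add a condition in genus zero:
\begin{enumerate}[start=4]
\item The classes $\beta\ne0$ with $N_{0,\beta}\neq0$ span $H_2(X,\QQ)$.
\end{enumerate}

\begin{theorem}\label{thm:bcov}
Assume (1)--(4). There exist a finitely generated $\QQ$-algebra $\cA\subset\LL$ with an exhaustive filtration $\cA_0\subset\cA_1\subset\cdots$, a square root $\varpi$ of an element of $\LL^\times$, and $\rho\in G(\LL(\varpi))$ with $\rho_0=\varpi$, such that:
\begin{enumerate}[label=(\alph*)]
\item The algebra $\cA$ is \'etale over a polynomial ring $\QQ[x_1,\dots,x_r]$ with $\det(\theta_ix_j)\ne0$. In the frame $\rho$, the matrices of $\nabla_{\partial/\partial x_j}$ have entries in $\cA$.
\item The Feynman sum $f_{g,n}=(\rho^*c^X)_{g,n}$ takes values in $\cA_{2g-2+n}$.
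\item We have $\dim_\QQ\cA_k=O(k^r)$. For some real ample class $\omega$ and some constant $C$, every nonzero element of $\cA_k$ has $\omega$-order at most $Ck$ at $Q=0$.
\end{enumerate}
\end{theorem}

Thus $\Spec\cA$ plays the role of the moduli space of the mirror, and $Q\mapsto x(Q)$ that of the mirror map. The frame $\rho$ is built from derivatives of $F_0$ and the $x_j$. The holomorphic ambiguity is
\[
f_{g,0}=\varpi^{2-2g}\big(F_g+\text{graphs with vertices of genus}<g\big).
\]
By (c), once $\cA_\bullet$ and $\rho$ are known, $F_g$ is determined by the lower genera and by the $N_{g,\beta}$ of degree $O(g)$.

\begin{remark}
We do not prove these statements for all Calabi--Yau threefolds. Every $X$ has ample normal bundle in a resolved cone over itself, so removing (2) would amount to the general conjecture. We also do not compute $C$ or construct a mirror threefold. Formula \eqref{eq:feynman} is the A-model form of the Feynman rule. For its comparison with the original form in the case of the quintic, see \cite[Thm~3]{CGL2}.
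\end{remark}

\subsection{Applications}

Theorem \ref{thm:bcov} gives the polynomial structure of Yamaguchi--Yau and the holomorphic anomaly equation (Section \ref{sec:hae}). Define $\mathsf F_{g,n}(\gamma)=(\gamma^*f)_{g,n}$, a regular function on $\Spec\cA\times G$. We view $S\in\Sym^2H^2$ as a map $H^4\to H^2$, so that $\id-S\in G$.

\begin{corollary}\label{cor:hae}
Assume (1)--(4). Then $c^X=\mathsf F(\rho^{-1})$. In particular, all $\theta_{i_1}\cdots\theta_{i_n}F_g$ with $2g-2+n>0$ lie in the ring generated by $\cA$ and the entries of $\rho$. For $g\geq2$,
\[
\frac{d}{dt}\Big|_{t=0}\mathsf F_{g,0}\big(\gamma(\id-tS)\big)=\frac12\Big(\mathsf F_{g-1,2}(\gamma)+\sum_{h=1}^{g-1}\mathsf F_{h,1}(\gamma)\otimes\mathsf F_{g-h,1}(\gamma)\Big)(S).
\]
\end{corollary}

In Picard rank one the moduli space is rational (Section \ref{sec:rankone}).

\begin{corollary}\label{cor:rankone}
Assume (1)--(4) and $r=1$. Then $\Frac\cA=\QQ(x)$ for some $x$, and the section $\varpi\one$ of the quantum connection satisfies a linear differential equation of order four with coefficients in $\QQ(x)$.
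\end{corollary}

Finally we list some cases in which the hypotheses hold (Section \ref{sec:examples}).

\begin{corollary}\label{cor:examples}
A fourfold $Y$ satisfying (1)--(3) exists in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item $X$ is an ample Cartier divisor in a normal projective fourfold with a rationally connected resolution, for instance in a log terminal Fano fourfold.
\item $X$ is an anticanonical divisor in the smooth locus of a projective toric fourfold with nef and big anticanonical class, and the toric divisors span $H^2(X,\QQ)$.
\item $X$ is the transverse zero locus of a section $s$ of a vector bundle $E$ on a projective variety $P$ that is smooth along $X$. Line bundles on $P$ span $H^2(X,\QQ)$. For some line bundle $A$ with $A|_X$ big, there is $s'\in H^0(P,E\otimes A^{-1})$ whose restriction to $X$ does not lift along $ds$ to $H^0(X,T_P\otimes A^{-1})$.
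\item $X$ is the quotient of $X'$ by a finite group that acts on a pair $X'\subset Y'$ satisfying (1)--(3) and acts freely on $X'$.
\end{enumerate}
\end{corollary}

\subsection{Contents of the paper}

We realize $X$ as a fixed component in two varieties with $\CC^*$-action (Section \ref{sec:master}). The first is the deformation to the normal cone, which appears in \cite{CJW} and serves as a master space in \cite{FL,Ir}. We then show that a Feynman transform of $c^X$ has values that are ratios of series polynomial in the equivariant parameter (Section \ref{sec:fixed}). As in \cite{CGL2}, this is done by factoring an $R$-matrix. In place of explicit formulas we use the holomorphic $3$-form of $X$ to isolate its contribution. The idea of distinguishing eigenspaces of quantum multiplication by Hodge theory is from \cite{KKPY}.

Section \ref{sec:field} contains the counting argument and the proof of Theorem \ref{thm:main}. Section \ref{sec:moduli} proves Theorem \ref{thm:bcov}, and Section \ref{sec:applications} treats the applications. Appendix \ref{sec:appendix} proves the localization formula in the form we need.

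\subsection{Conventions}

Varieties are complex unless stated otherwise. The \emph{degree} of a cohomology class is half its usual degree, and odd classes obey the Koszul sign rule. The classes $\bar\psi_i$ are pulled back from $\Mbar_{g,n}$. For a series $U(z)$ of maps between spaces with pairings, $U^\dagger(z)$ is the adjoint of $U(-z)$. We call $U$ \emph{symplectic} if it is invertible with inverse $U^\dagger$.

\section{The master spaces}\label{sec:master}

\subsection{Two families of targets}

Let $T=\CC^*$, with equivariant parameter $\lambda$.

\begin{definition}
A \emph{master space} is a smooth $T$-variety $W$ with a projective equivariant morphism to $\AA^1$, on which $T$ acts by scaling, such that $X$ is a connected component of the fixed locus $Z$ and:
\begin{enumerate}[label=(M\arabic*)]
\item Line bundles on $W$ span $H^2(X,\QQ)$.
\item $H^{p+3,p}(Z\setminus X)=0$ for all $p$.
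\item Some equivariant line bundle has a weight on $X$ that differs from its weights on $Z\setminus X$.
\end{enumerate}
We write $L_W=c_1(N_{X/W})$.
\end{definition}

The fixed locus lies over $0$, so it is projective. After twisting by a high power of an ample bundle, the line bundle in (M3) may be taken ample.

\begin{lemma}
The blow-up $W_1$ of $Y\times\AA^1$ along $X\times0$ is a master space with $L_{W_1}=N$.
\end{lemma}
\begin{proof}
The fixed locus consists of the proper transform $Y_0$ of $Y\times0$ and a copy of $X$ with normal bundle $N\oplus\OO_X$. Since $H^2(X)$ has type $(1,1)$, condition (3) and the semisimplicity of polarizable Hodge structures give (M1). Condition (2) and $h^{4,1}(Y)=h^{0,3}(Y)$ give (M2). For (M3) take $\OO(Y_0)$.
\end{proof}

Since $N$ is big, we may fix an integer $m_0>0$ and an effective divisor $\Sigma$ such that
\begin{equation}\label{eq:L}
L=m_0N-\Sigma\quad\text{is ample.}
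\end{equation}

\begin{lemma}\label{lem:W2}
There is a master space $W_2$ with $L_{W_2}=-\Sigma$ such that every real ample class on $X$ extends to an ample class on $W_2$.
\end{lemma}
\begin{proof}
Let $e$ be the equation of $\Sigma$, and let $t$ be the coordinate on $\AA^1$. In the blow-up of $X\times\AA^1$ along the ideal $(e,t)$, the chart $t=eu$ is the total space of $\OO_X(-\Sigma)$. Let $W_2$ be a projective equivariant resolution of this blow-up that does not change the smooth locus. The zero section of the chart is a fixed divisor $X$.

The other fixed components lie over $\Sigma\times0$. Such a component either has dimension at most two or is an exceptional divisor over the smooth variety $X\times\AA^1$. In the second case it is uniruled. This gives (M2). Condition (M1) is clear, and for (M3) take $\OO(X)$.

Let $\pi\colon W_2\to X$ be the projection and let $E$ be ample relative to $X\times\AA^1$. If $\omega$ is ample on $X$, then $\pi^*(\omega-\epsilon E|_X)+\epsilon E$ is ample for small $\epsilon>0$ and restricts to $\omega$.
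\end{proof}

\subsection{The coefficient rings}\label{sec:rings}

By (M1), the restrictions of ample classes of a master space fill an open cone in $H^2(X,\RR)$. Choose $\omega$ in this cone for $W_1$ so that $\omega$ is injective on $H_2(X,\ZZ)/\mathrm{tors}$.

On each $W\in\{W_1,W_2\}$ choose equivariant ample line bundles $A_1,\dots,A_m$, not necessarily independent, with the following properties. The bundle $A_1$ satisfies (M3). The classes $A_i|_X$ span $H^2(X,\QQ)$, and $\omega$ is a combination of them with strictly positive coefficients. On $W_2$ we require the same for $L$, as Lemma \ref{lem:W2} allows.

We weight a curve class $\beta$ of $W$ by $y^\beta=\prod y_i^{A_i\cdot\beta}$ and put $\partial_i=y_i\partial/\partial y_i$. The argument turns on the difference between the rings
\[
B=\QQ[\lambda][[y_1,\dots,y_m]]\ \subset\ \hat B=\QQ(\lambda)[[y_1,\dots,y_m]].
\]
Let $\FF\subset\hat\FF$ be their fraction fields.

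\subsection{Localization}

Let $\cH=H^*(Z,\QQ(\lambda))\cong H_T^*(W)\otimes\QQ(\lambda)$, with pairing $\eta(a,b)=\int_Zab/e_T(N_{Z/W})$. Let $c^W$ denote the equivariant ancestor invariants of $W$, and $*_W$ its small quantum product. On insertions from $H_T^*(W)[z]$,
\begin{equation}\label{eq:polynomial}
c^W_{g,n}\ \text{ takes values in }\ \lambda^{-1}B.
\end{equation}
Indeed, the moduli spaces of stable maps are proper over $\AA^1$, whose equivariant Borel--Moore homology is $\QQ[\lambda]\cdot[\AA^1]$. In particular the operators $A_i*_W$ are defined over $\FF$.

For $\tau\in\cH[[y]]$, let $c^{Z,\tau}$ and $*_\tau$ denote the ancestor invariants and the quantum product of $Z$ at $\tau$, twisted by $1/e_T(R\pi_*f^*N_{Z/W})$.

We need the general form of Givental's action \cite{Gi01}, \cite[Section~2]{PPZ}. Let $\cH'$ be a space with a pairing $\eta'$ and a distinguished vector $\one'$, and let $\Psi\colon\cH'[[z]]\to\cH[[z]]$ be symplectic. Then $\Psi^*c$ is the sum over stable graphs with $\Psi(z)a_i$ on the legs,
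\begin{equation}\label{eq:givental}
\frac{\eta^{-1}-(\Psi(z)\otimes\Psi(w))\eta'^{-1}}{z+w}\ \text{ on edges},\qquad\sum_k\frac1{k!}c_{g_v,n_v+k}(\,\cdot\,,\mathsf T^{\otimes k})\ \text{ at vertices},
\end{equation}
where $\mathsf T=z(\one-\Psi(z)\one')$ is the \emph{translation}. The sum over $k$ is finite if $\mathsf T=O(z^2)$, and it converges if the linear term of $\mathsf T$ is $O(y)$. If $U$ is symplectic with translation $O(z^2)$, then $(\Psi U)^*=U^*\Psi^*$.

\begin{proposition}\label{prop:localization}
There exist an even class $\tau\in\cH[[y]]$ with $\tau=O(y)$, and an even symplectic operator $\Psi=\id+O(y)$ in $\End(\cH)[[z,y]]$, such that $c^W=\Psi^*c^{Z,\tau}$ and
\begin{equation}\label{eq:intertwine}
\Psi\circ(z\partial_i-A_i*_W)=\big(z\partial_i-(A_i+\partial_i\tau)*_\tau\big)\circ\Psi .
\end{equation}
\end{proposition}

This is due to Givental \cite{Gi01} for isolated fixed points and to Coates--Givental--Tseng \cite{CGT} for toric bundles. Their argument works in our setting, and we give it in Appendix \ref{sec:appendix}.

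\section{Calculation on the fixed component}\label{sec:fixed}

Fix $W\in\{W_1,W_2\}$. Let $N_{X/W}=\bigoplus N_w$ be the weight decomposition, and put $\varepsilon=\prod_w(w\lambda)^{\rk N_w}$. Let $\tau_X$ be the $H^2(X)$-component of $\tau$. Define a homomorphism $\varsigma\colon\Lambda\to\hat B$ by
\begin{equation}\label{eq:mirror}
\varsigma(Q^\beta)=y^\beta e^{\tau_X\cdot\beta}\prod_w(w\lambda)^{-c_1(N_w)\cdot\beta}.
\end{equation}
Since $\beta\mapsto y^\beta$ is injective and $\tau_X=O(y)$, it extends to an embedding $\LL\to\hat\FF$. We have
\begin{equation}\label{eq:chain}
\partial_i\varsigma(Q^\beta)=(h_i\cdot\beta)\,\varsigma(Q^\beta),\qquad h_i=A_i|_X+\partial_i\tau_X\in H^2\otimes\hat B,
\end{equation}
and the $h_i$ span $H^2\otimes\hat\FF$. The pullback of the quantum connection along $\varsigma$ is given by the operators $\partial_i-h_i*$. The goal of this section is the following.

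\begin{proposition}\label{prop:rational}
There exist $\gamma\in G(\hat\FF)$ and $0\neq\Delta\in B$ such that
\begin{enumerate}[label=(\alph*)]
\item the operators $\gamma^{-1}\circ(\partial_i-h_i*)\circ\gamma$ are defined over $\FF$, and
\item $(\gamma^*\varsigma c^X)_{g,n}$ takes values in $\Delta^{-(2g-2+n)}B$.
\end{enumerate}
\end{proposition}

\subsection{The twisted invariants}

\begin{lemma}\label{lem:twisted}
On homogeneous insertions from $H^*(X)[z]$ of total degree greater than $n$, the form $c^{Z,\tau}_{g,n}$ vanishes. On insertions from $H[z]$ of total degree $n$, it equals $\varepsilon^{g-1}\varsigma c^X_{g,n}$.
\end{lemma}
\begin{proof}
The $H^0$-component of $\tau$ does not affect ancestor invariants, since the rest of the integrand is pulled back under forgetting the corresponding marking. The other components of $\tau$ have degree at least $1$. The virtual dimension of $\Mbar_{g,n+k}(X,\beta)$ is $n+k$, which gives the vanishing.

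In total degree $n$, only $\tau_X$ and the degree zero part of the twisting class contribute. The latter is $\varepsilon^{g-1}\prod_w(w\lambda)^{-c_1(N_w)\cdot\beta}$ by Riemann--Roch. Now apply the divisor equation.
\end{proof}

On $X$, the bivector $\eta^{-1}$ is $\varepsilon$ times the class of the diagonal, plus terms of degree greater than $3$. So the lemma shows that $a*_\tau b$ has no terms of degree less than $\deg a+\deg b$. For even $a$ and $b$, its part of that degree is the small quantum product of $X$, pulled back by $\varsigma$.

Let $u_i\in\hat B$ be the $H^0(X)$-component of $A_i+\partial_i\tau$. It follows that $(A_i+\partial_i\tau)*_\tau-u_i$ is nilpotent on $H^*(X)$.

\subsection{The splitting}

Call a series $\sum a_kz^k\in\FF[[z]]$ \emph{tame} if $\Delta^{k+1}a_k\in B$ for some $0\ne\Delta\in B$ and all $k$. Tame series form an $\FF$-algebra. If $M$ is a tame matrix with $M(0)=\id$, then the binomial series $M^{-1/2}$ is tame.

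Let $\pi_X$ be the projection of $\cH$ onto $H^*(X)$, and put $P=\Psi^{-1}\pi_X\Psi=\sum P_kz^k$.

\begin{lemma}\label{lem:projector}
The $u_i$ lie in $\FF$, and $P$ is tame.
\end{lemma}
\begin{proof}
Let $C=A_1*_W$. By \eqref{eq:intertwine}, $\Psi(0)$ conjugates $C$ to $(A_1+\partial_1\tau)*_\tau$. Modulo $y$, the eigenvalues of this operator are the weights of $A_1$. By (M3), $u_1$ is the only eigenvalue that reduces to the weight on $X$, and $P_0$ is the projector onto its generalized eigenspace.

By virtual localization, each coefficient of $C$ is induced by an algebraic cycle on $Z\times Z$ with coefficients in $\QQ(\lambda)$. Hence $C$ preserves $\bigoplus_pH^{p+3,p}(Z)$. By (M2) this space is the line $H^{3,0}(X)$. The eigenvalue of $C$ on this line reduces to the weight on $X$, so it equals $u_1$. It is also a $\CC$-linear combination of entries of $C$. Therefore $u_1\in\hat\FF\cap(\FF\otimes_\QQ\CC)=\FF$. It follows that $P_0$ is defined over $\FF$, and so is $u_i=\mathrm{tr}(P_0\circ A_i*_W)/\rk P_0$.

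We have $P^2=P$, and $z\partial_1P=[C,P]$ by \eqref{eq:intertwine}. For $k\geq1$ these equations read
\[
[C,P_k]=\partial_1P_{k-1},\qquad P_k-P_0P_k-P_kP_0=\sum_{0<j<k}P_jP_{k-j}.
\]
The first determines the off-diagonal blocks of $P_k$ with respect to $P_0$, and the second determines the diagonal blocks. Thus
\[
P_k=\mu(\partial_1P_{k-1})+\nu\Big(\sum_{0<j<k}P_jP_{k-j}\Big)
\]
for two linear maps $\mu,\nu$ that are defined over $\FF$ and independent of $k$. Let $d\in B$ be a common denominator of $\mu$, $\nu$ and $P_0$. By induction $d^{\,6k-3}P_k$ has entries in $B$ for $k\geq1$.
\end{proof}

We straighten $P$ by the formula of \cite[Ch.~I, \S4.6 and \S6.8]{Ka}. Put
\[
R_1=PP_0+(\id-P)(\id-P_0),\qquad R=R_1(R_1^\dagger R_1)^{-1/2}.
\]
Since $P^\dagger=P$, the operator $R_1^\dagger R_1$ commutes with $P_0$. So $R=\id+O(z)$ is tame, even and symplectic, and $PR=RP_0$.

Let $\cE\subset H^*(Z)\otimes\FF$ be the even part of the image of $P_0$. Then $\Psi R$ restricts to a symplectic isomorphism
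\[
\Phi\colon(\cE\otimes\hat\FF)[[z]]\longrightarrow(H\otimes\hat\FF)[[z]],
\]
and it maps $\cE^\perp$ to series with coefficients in $H^\perp=H^3(X)\oplus H^*(Z\setminus X)$.

\subsection{The filtration}

Let $\cV^p\subset(H\otimes\hat\FF)((z))$ consist of the series all of whose terms have degree at least $p$, so that $\cV^p=z^p\cV^0$. We call an operator \emph{filtered} if it preserves every $\cV^p$, and we write $\gr$ for the induced operator on $\cV^0/\cV^1\cong H\otimes\hat\FF$. The operators
\[
\mathcal D_i=\partial_i-z^{-1}\big((A_i+\partial_i\tau)*_\tau-u_i\big)
\]
are filtered, with $\gr\mathcal D_i=\partial_i-h_i*$. By \eqref{eq:intertwine} and Lemma \ref{lem:projector}, the operators $\Phi^{-1}\mathcal D_i\Phi$ are defined over $\FF((z))$.

\begin{lemma}\label{lem:frame}
There is a tame symplectic isomorphism $U$ from $(H\otimes\FF)[[z]]$, with the pairing $\varepsilon^{-1}\eta_X$, to $\cE[[z]]$, such that $\Phi U$ is filtered and $\gr(\Phi U)\in G(\hat\FF)$.
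\end{lemma}
\begin{proof}
By hard Lefschetz, $H$ is generated by $H^2$. So the iterated derivatives of $\one$ under the $\gr\mathcal D_i$ span $\cV^0/\cV^1$. By Nakayama's lemma and the Leibniz rule, $\cV^0$ is generated over $\hat\FF[[z]]$ by the vectors $\mathcal D_{i_1}\cdots\mathcal D_{i_j}s$, where $j\le3$ and $s$ runs over any basis of $(H\otimes\hat\FF)[[z]]$. Taking the image under $\Phi$ of a basis of $\cE$, we see that $\Phi^{-1}\cV^0$ is defined over $\FF$.

For $0\le p\le3$, the module $\Phi^{-1}\cV^p\cap(\cE\otimes\hat\FF)[[z]]$ is therefore defined over $\FF$. It contains $z^3\cE$, and its reduction modulo $z$ corresponds under $\Phi(0)$ to $H^{\geq2p}$. Choose a basis of $\cE$ adapted to this flag, and lift the vectors of level $p$ to polynomials in $\cE[z]\cap\Phi^{-1}\cV^p$. Sending a basis of $H^{2p}$ to these lifts defines $U_1$, polynomial in $z$ over $\FF$, such that $\Phi U_1$ is filtered and $\gr(\Phi U_1)$ is invertible and preserves the flag $H^{\le2p}$.

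The operator $M=U_1^\dagger U_1=(\Phi U_1)^\dagger\Phi U_1$ is filtered and polynomial over $\FF$. The form $\langle a,(\gr M)b\rangle$ is the pullback of $\langle\,,\rangle$ by $\gr(\Phi U_1)$. It is thus a symplectic form over $\FF$ for which the flag is self-dual. Any two such forms differ by a flag-preserving automorphism over $\FF$. Composing $U_1$ with the graded extension of such an automorphism, we may assume $\gr M=\id$.

In a basis of $\cV^0$ consisting of vectors $z^{-p}a$ with $a\in H^{2p}$, we now have $M=\id+O(z)$. So $M^{-1/2}$ is filtered and tame, and we take $U=U_1M^{-1/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rational}}

Put $\gamma=\gr(\Phi U)$. Applying $\gr$ to $(\Phi U)^{-1}\mathcal D_i\Phi U$ gives (a).

For (b), let $\tilde U=R\circ(U\oplus\id_{\cE^\perp})$, with distinguished vector $\one'=\tilde U(0)^{-1}\one$. Its translation is $O(z^2)$, so Proposition \ref{prop:localization} gives
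\begin{equation}\label{eq:twosides}
\tilde U^*c^W=(\Psi\tilde U)^*c^{Z,\tau}.
\end{equation}
We evaluate both sides on homogeneous $a_1,\dots,a_n\in H[z]$ of total degree $n$, where $n\geq1$.

Consider the left side. At a vertex with $k$ translations, the total power of $z$ is at most $3g_v-3+n_v+k$, and each translation uses at least $z^2$. So in any nonzero term, the number of factors and the total power of $z$ are bounded by a fixed multiple of $2g-2+n$. Since $\tilde U$ is tame, \eqref{eq:polynomial} shows that the left side lies in $\Delta^{-(2g-2+n)}B$ for a fixed $\Delta$.

Consider the right side. The edge bivector is the sum of a part in $H\otimes H$ and a part in $H^\perp\otimes H^\perp$. The first part is $\varepsilon V_\gamma$ plus terms of degree greater than $2$. The translation on $X$ is $(1-b)z\one$ plus terms of degree greater than $1$. Here $b=1+O(y)$ is the $H^0(X)$-component of $\Psi(0)\one$. We also have $b=\gamma_0e_0$, where $e_0\in\FF$ is the $H^0$-component of $\one'$.

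Fix a term of the graph sum with homogeneous insertions. For a vertex on $X$, call the total degree of its insertions minus their number its \emph{excess}. If the term is nonzero, Lemma \ref{lem:twisted} says that every excess is at most $0$. Now sum the excesses. The legs contribute $0$ in total. Each translation and each edge in $H\otimes H$ contributes at least $0$. Each half-edge in $H^3(X)$ contributes at least $1/2$.

Hence every excess is $0$, no half-edge carries $H^3(X)$, and only the leading terms above occur. Since the graph is connected and has a leg on $X$, all its vertices lie on $X$. By the dilaton equation, the translations at a vertex sum to the factor $b^{-(2g_v-2+n_v)}$. So the right side of \eqref{eq:twosides} equals
\[
\varepsilon^{g-1}e_0^{-(2g-2+n)}(\gamma^*\varsigma c^X)_{g,n}(a_1,\dots,a_n).
\]
After enlarging $\Delta$, this proves (b) for $n\geq1$. For $n=0$, the dilaton equation at the vertices of \eqref{eq:feynman} gives $(\gamma^*\varsigma c^X)_{g,1}(z\one)=(2g-2)(\gamma^*\varsigma c^X)_{g,0}$. \qed

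\section{The field of algebraic functions}\label{sec:field}

We now use both master spaces, marking the objects attached to $W_j$ with a subscript $j$. For a pair $\Delta=(\Delta_1,\Delta_2)$ with $0\ne\Delta_j\in B_j$, define
\[
\cK(\Delta)=\{f\in\LL:\ \Delta_j\,\varsigma_j(f)\in B_j\ \text{ for }j=1,2\}.
\]
The union of these vector spaces is the field
\[
\cK=\varsigma_1^{-1}(\FF_1)\cap\varsigma_2^{-1}(\FF_2)\subset\LL.
\]

\subsection{A bound on leading exponents}

For $0\ne f\in\Lambda$, let $v(f)$ be the exponent $\beta$ of $f$ that minimizes $\omega\cdot\beta$. It is unique by the choice of $\omega$. This extends to a valuation $v\colon\LL^\times\to H_2(X,\ZZ)/\mathrm{tors}$ with residue field $\QQ$. Fix a norm on $H_2(X,\RR)$.

On each master space write $\omega=\sum\omega_iA_i|_X$ with $\omega_i>0$. Give $y_i$ weight $\omega_i$, and give $\lambda$ weight $0$. The \emph{initial form} of a series is its part of lowest weight. Initial forms are multiplicative, and for an element of $B$ the initial form is a polynomial in $\lambda$ and $y$. Let $\deg\Delta$ be the sum of the total degrees of the initial forms of $\Delta_1$ and $\Delta_2$. Then $\deg(\Delta\Delta')=\deg\Delta+\deg\Delta'$.

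\begin{lemma}\label{lem:bound}
There is a constant $C$ such that $|v(f)|\le C\deg\Delta$ for every $\Delta$ and every nonzero $f\in\cK(\Delta)$.
\end{lemma}
\begin{proof}
Let $\beta=v(f)$. By \eqref{eq:mirror}, the initial form of $\varsigma_j(f)$ is a nonzero rational multiple of $y^\beta\lambda^{-L_{W_j}\cdot\beta}$. Its product with the initial form of $\Delta_j$ is a polynomial in $\lambda$ and $y$. Comparing exponents gives
\[
L_{W_j}\cdot\beta\le\deg\Delta,\qquad A_i\cdot\beta\geq-\deg\Delta.
\]
By \eqref{eq:L}, the first inequalities imply $L\cdot\beta\le(m_0+1)\deg\Delta$. On $W_2$, the class $L$ is a strictly positive combination of the $A_i|_X$. So each $A_i\cdot\beta$ is also bounded above by a fixed multiple of $\deg\Delta$. The $A_i|_X$ span $H^2$, and the lemma follows.
\end{proof}

The dimension of a subspace of $\LL$ is at most the number of values that $v$ takes on it. Therefore
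\begin{equation}\label{eq:count}
\dim_\QQ\cK(\Delta)\le C'(1+\deg\Delta)^s,\qquad s=\rk v(\cK^\times)\le r,
\end{equation}
with $C'$ independent of $\Delta$. Also $\cK(1,1)=\QQ$.

\begin{proposition}\label{prop:field}
The field $\cK$ is finitely generated over $\QQ$, of transcendence degree at most $r$.
\end{proposition}
\begin{proof}
Choose $x_1,\dots,x_s\in\cK$ with linearly independent values under $v$. They are algebraically independent, and they lie in some $\cK(\Delta)$. Let $f\in\cK(\Delta')$, and suppose $1,f,\dots,f^{d-1}$ are linearly independent over $\QQ(x)$. Then the products $x^\alpha f^i$ with $|\alpha|\le k$ and $i<d$ are linearly independent elements of $\cK(\Delta^k\Delta'^d)$. By \eqref{eq:count},
\[
d\binom{k+s}{s}\le C'(1+k\deg\Delta+d\deg\Delta')^s.
\]
Letting $k\to\infty$ gives $d\le C's!\,(1+\deg\Delta)^s$. So every element of $\cK$ is algebraic of bounded degree over $\QQ(x)$. By the primitive element theorem, $\cK$ is finite over $\QQ(x)$.
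\end{proof}

\subsection{The orbit of the correlators}\label{sec:orbit}

Let $J_M$ be the finite-dimensional $\QQ$-vector space of systems of correlators truncated to $2g-2+n\le M$. The group $G$ acts on it algebraically by \eqref{eq:feynman}. Let $c_M\in J_M\otimes\LL$ be the truncation of $c^X$, and let $O_M$ be its orbit.

\begin{lemma}\label{lem:orbit}
The orbit $O_M$ is defined over $\cK$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:rational}, the base change of $O_M$ along $\varsigma_j$ is the orbit of an $\FF_j$-point. So $\varsigma_j$ maps the coefficients of the reduced Gr\"obner basis of the ideal of $\overline O_M$ into $\FF_j$. Thus $\overline O_M$ is defined over $\cK$, and so is its unique open orbit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The stabilizers of the $c_M$ form a decreasing chain of algebraic groups, which is constant from some $M_0$ on. For $M\geq M_0$ the projection $O_M\to O_{M_0}$ is therefore an isomorphism, and it is defined over $\cK$. Hence all values of $c^X$ lie in the field $\cK(c_{M_0})$. By Proposition \ref{prop:field} this field is finitely generated. Its transcendence degree is at most
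\[
r+\dim G=(3r^2+7r+4)/2.
\]
A subfield of a finitely generated field is finitely generated, so the first statement follows.

For the second, choose a point of $O_{M_0}$ over a finite extension $\cK'\subset\overline\LL$ of $\cK$. It has the form $\gamma^*c_{M_0}$ with $\gamma\in G(\overline\LL)$. By the same isomorphisms, $\gamma^*c_M$ is defined over $\cK'$ for every $M$.
\end{proof}

\section{The mirror moduli space}\label{sec:moduli}

In this section we assume (4).

\subsection{Coordinates}

\begin{lemma}\label{lem:coordinates}
There are $x_1,\dots,x_r\in\cK$ with $\det(\theta_ix_j)\neq0$.
\end{lemma}
\begin{proof}
Otherwise some nonzero derivation $\vartheta=\sum\vartheta_i\theta_i$ with $\vartheta_i\in\LL$ kills $\cK$. By Lemma \ref{lem:orbit}, $\vartheta(c_M)$ is tangent to $O_M$ at $c_M$. So the solutions $\xi\in\mathrm{Lie}(G)\otimes\LL$ of $\vartheta(c_M)=\xi\cdot c_M$ form a decreasing chain of nonempty affine spaces. Hence $\vartheta(c^X)=\xi\cdot c^X$ for some $\xi$.

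We evaluate this equation in genus zero on copies of $s=\sum s_iD_i$. Put
\[
\phi=\tfrac16\int_Xs^3+\sum_{\beta\ne0}N_{0,\beta}Q^\beta e^{s\cdot\beta},\qquad\phi_i=\frac{\partial\phi}{\partial s_i},\qquad\phi_0=\sum_is_i\phi_i-2\phi.
\]
Let $\phi_i'$ and $\phi_0'$ be these series with the terms of degree at most $1$ in $s$ removed. By the divisor and dilaton equations, they equal $\sum_{n\geq2}c^X_{0,n+1}(a,s^{\otimes n})/n!$ for $a=D_i$ and $a=z\one$ respectively.

Now $\vartheta(c^X)$ gives $\sum\vartheta_i\phi_i'$ plus a quadratic form in $s$. On the other side we differentiate \eqref{eq:feynman}. The prefactor gives a multiple of $\phi'_0$, while the legs and the graphs with one edge give a quadratic form in $s_i,\phi'_i,\phi'_0$. Since $\vartheta\ne0$, we obtain a nonzero polynomial relation of degree at most $2$ among $s_i,\phi_i,\phi_0$ over $\LL$.

The functions $1,s_i,\phi_i,\phi_0$ are the components of the vector
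\[
e^s\cdot\mathcal J(Qe^s),\qquad\text{where}\quad\mathcal J(Q)=\one+\sum_{\beta\neq0}N_{0,\beta}Q^\beta(\beta-2[\mathrm{pt}]).
\]
Here $\beta$ is viewed in $H^4$. So this vector is a zero of a nonzero quadratic form $\sum_\alpha Q^\alpha q_\alpha$, where we have cleared denominators and the $q_\alpha$ are quadratic forms on $H$. The functions $e^{s\cdot\beta}$ are linearly independent over $\QQ[s]$. Comparing coefficients therefore gives $q_\alpha(e^s\mathcal J(Q))=0$ for every $\alpha$.

The space of rational quadratic forms $q$ with $q(e^s\mathcal J(Q))=0$ is thus nonzero. It is stable under the unipotent group $\exp H^2$, so it contains a nonzero invariant form $q$. Since $H^2$ generates $H$, the associated bilinear form is $q(a,b)=\ell(\bar ab)$ for a linear form $\ell$. By symmetry, $\ell$ vanishes on $H^2\oplus H^6$. Finally,
\[
0=q(\mathcal J,\mathcal J)=\ell(\one)+2\sum_{\beta\ne0}N_{0,\beta}\,\ell(\beta)Q^\beta.
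\]
By (4) this forces $\ell=0$, a contradiction.
\end{proof}

Let $\delta_k=\partial/\partial x_k\in\sum\LL\theta_i$. These derivations preserve $\cK$, which is finite over $\QQ(x)$ by Proposition \ref{prop:field}. On each master space, the matrix $(\partial_i\varsigma(x_k))$ has entries in $\FF$ and has rank $r$. So there are $\tilde\delta_k\in\sum\FF\partial_i$ dual to the $\varsigma(x_k)$. By \eqref{eq:chain},
\begin{equation}\label{eq:lift}
\tilde\delta_k\circ\varsigma=\varsigma\circ\delta_k.
\end{equation}

\subsection{The coordinate ring}

\begin{lemma}\label{lem:ring}
For every sufficiently divisible $\Delta$, the ring $\cA=\bigcup_k\cK(\Delta^k)$ is finitely generated and \'etale over $\QQ[x]$, with fraction field $\cK$.
\end{lemma}
\begin{proof}
Choose a finitely generated \'etale $\QQ[x]$-algebra $\cA^\circ$ with fraction field $\cK$. The class group of a normal variety over $\QQ$ is finitely generated (see \cite{Kahn}). After localizing, we may therefore assume that $\cA^\circ$ is factorial. Take $\Delta$ so divisible that $\cA^\circ\subset\cA$ and the $\tilde\delta_k$ preserve the regular rings $B_j[1/\Delta_j]$.

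Let $a/b\in\cA$ with $a,b\in\cA^\circ$ coprime. We claim that $\varsigma_j(b)$ is a unit in $B_j[1/\Delta_j]$. If not, it lies in a prime $\mathfrak P$ of height one. Then $\mathfrak p=\varsigma_j^{-1}(\mathfrak P)\cap\cA^\circ$ contains $a$ and $b$, so it has height at least two. Since $\cA^\circ$ is smooth, there are $t_1,t_2\in\mathfrak p$ such that $(\delta_kt_l)$ has rank two modulo $\mathfrak p$. But the local ring at $\mathfrak P$ is a discrete valuation ring, in which one of the $\varsigma_j(t_l)$ divides the other. By \eqref{eq:lift} the rank is at most one. This proves the claim.

So $\cA$ is obtained from $\cA^\circ$ by inverting prime elements. Consider the map sending $f\in\cA^\times$ to the orders of $\varsigma_j(f)$ along the finitely many primes of height one containing $\Delta_j$, for $j=1,2$. By normality of $B_j$, its kernel lies in $\cK(1,1)=\QQ$. Hence $\cA^\times/\QQ^\times$ has finite rank, and only finitely many primes are inverted.
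\end{proof}

\subsection{The frame}

By hard Lefschetz, a general $h\in H^2\otimes\LL$ has $h*h*h\ne0$ and gives an isomorphism $h*\colon H^2\to H^4$. So we can choose a rational linear combination $\delta=\sum m_i\theta_i$ of the $\delta_k$ for which $h=\sum m_iD_i$ has both properties. Put
\[
\varpi=\langle\one,\nabla_\delta^3\one\rangle^{-1/2},\qquad\Omega=\varpi\one.
\]
The vectors
\[
\Omega,\qquad\nabla_{\delta_k}\Omega,\qquad\nabla_\delta\nabla_{\delta_k}\Omega,\qquad\nabla_\delta^3\Omega\qquad(1\le k\le r)
\]
form a frame $\mathsf b$ adapted to the flag $H^{\le2p}$, with entries in $\varpi\LL$.

\begin{proof}[Proof of Theorem \ref{thm:bcov}]
Fix a master space, let $\gamma$ be as in Proposition \ref{prop:rational}, and extend $\varsigma$ to $\LL(\varpi)$. By part (a) of that proposition and \eqref{eq:lift},
\[
\gamma_0^2\,\varsigma(\varpi)^{-2}=\langle\gamma\one,\nabla_{\tilde\delta}^3\gamma\one\rangle\in\FF.
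\]
So $\varsigma(\Omega)=\varphi\,\gamma\one$ with $\varphi^2\in\FF$. Differentiating and using (a) again, we find that $\varphi^{-1}\gamma^{-1}\varsigma(\mathsf b)$ has entries in $\FF$.

The Gram matrix of $\mathsf b$ and the matrices of the $\nabla_{\delta_k}$ in the frame $\mathsf b$ have entries in $\LL$. We have just seen that $\varsigma$ maps them into $\FF$, for both master spaces. So their entries lie in $\cK$. Hence there is a flag-preserving $\kappa\in\mathrm{GL}(H\otimes\cK)$ with $\kappa\one=\one$ such that $\rho=\mathsf b\kappa$ is symplectic. The connection matrices in the frame $\rho$ again have entries in $\cK$.

Write $\varsigma(\rho)=\gamma\sigma$. Then $\sigma\in G$ has entries in $\varphi\FF$, and
\[
\varsigma(\rho^*c^X)=\sigma^*(\gamma^*\varsigma c^X).
\]
Every term of \eqref{eq:feynman} has even total degree in the entries of the group element. So $\rho^*c^X$ has values in $\LL$, and only even powers of $\varphi$ occur on the right. A stable graph has at most $3g-3+n$ edges, and $\sum_v(2g_v-2+n_v)=2g-2+n$. Proposition \ref{prop:rational}(b) now shows that $f_{g,n}$ has values in $\cK(\Delta^{2g-2+n})$ for a fixed $\Delta$.

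Enlarge $\Delta$ so that Lemma \ref{lem:ring} applies and $\cA$ contains the entries of the connection matrices. Put $\cA_k=\cK(\Delta^k)$. This proves (a) and (b). Part (c) is Lemma \ref{lem:bound} together with \eqref{eq:count}.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{The holomorphic anomaly equation}\label{sec:hae}

\begin{proof}[Proof of Corollary \ref{cor:hae}]
By the group law, $c^X=(\rho^{-1})^*f$. Since $\rho$ is symplectic, the entries of $\rho^{-1}$ are linear in those of $\rho$, which gives the first two statements. The propagator of $\id-tS$ is $tS$. So the term linear in $t$ of $((\id-tS)^*\gamma^*f)_{g,0}$ is the sum over graphs with one edge carrying $S$. This is the stated formula.
\end{proof}

\subsection{Picard rank one}\label{sec:rankone}

\begin{proof}[Proof of Corollary \ref{cor:rankone}]
The field $\cK$ is the function field of a smooth projective curve $\mathcal C$ over $\QQ$. The valuation $v$ defines a rational point $p$ of $\mathcal C$. Let $x$ be a local parameter at $p$, and let $\beta=v(x)$. Since $r=1$, we have $N\cdot\beta>0$.

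Suppose $\mathcal C$ has positive genus. A rational map from a regular scheme to an abelian variety is a morphism \cite[8.4, Cor.~6]{BLR}. So $\varsigma_1$ defines a morphism $\Spec B_1\to\mathcal C$. The weight valuation is centered at the ideal $(y)$ and restricts to $v$. Hence the line $y=0$ maps to $p$.

It follows that $\varsigma_1(x)=a/b$ with $a,b\in B_1$ and $b(0,0)\ne0$. The initial form of $a$ is then a nonzero rational multiple of $b(\lambda,0)\,y^\beta\lambda^{-N\cdot\beta}$. This is not polynomial in $\lambda$, a contradiction. So $\mathcal C\cong\PP^1_\QQ$. The differential equation expresses $\nabla_\delta^4\Omega$ in the frame $\mathsf b$.
\end{proof}

\subsection{Ambient spaces}\label{sec:examples}

Condition (2) can be checked on the first neighborhood of $X$.

\begin{lemma}\label{lem:nonsplit}
If $N$ is big and the sequence $0\to T_X\to T_Y|_X\to N\to0$ does not split, then $H^0(Y,\Omega_Y^3)=0$.
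\end{lemma}
\begin{proof}
By adjunction, $\Omega^3_Y|_X\cong T_Y|_X\otimes N^{-1}$. For $k\geq1$ we have $H^0(N^{-k})=0$. We also have $H^0(T_X\otimes N^{-k})=0$, because $T_X$ is semistable of slope zero. Together with the hypothesis, this gives $H^0(\Omega^3_Y|_X\otimes N^{-k})=0$ for all $k\geq0$. So a $3$-form on $Y$ vanishes to infinite order along $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
In each case we have a projective fourfold $\overline Y$ that is smooth along $X$. We let $Y$ be a resolution that is an isomorphism over the smooth locus.

In (i), condition (1) is clear and (2) follows from rational connectedness. Log terminal Fano varieties are rationally connected by \cite{Zh}. Since $\overline Y\setminus X$ is affine, $IH^2(\overline Y)\to H^2(X)$ is an isomorphism. By the decomposition theorem \cite{BBD} it factors through $H^2(Y)$, which gives (3).

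In (ii), $Y$ is rational, and $N$ is nef with $N^3=(-K_{\overline Y})^4>0$. Condition (3) is assumed.

In (iii), let $a$ be the tautological section on the total space of $A$. Let $\overline Y$ be the closure in $\PP(\OO\oplus A)$ of the component of $\{s+as'=0\}$ that contains $X=\{s=a=0\}$. It is smooth along $X$, and $N=A|_X$. Its tangent bundle along $X$ is the kernel of $(ds,s')\colon T_P\oplus A\to E$. So the normal sequence splits only if $s'$ lifts, and Lemma \ref{lem:nonsplit} gives (2). Condition (3) follows by pulling back line bundles from $P$.

In (iv), let $\overline Y$ be the quotient of $Y'$. Bigness descends along the \'etale cover $X'\to X$, holomorphic forms on $Y$ pull back to $Y'$, and (3) follows by taking invariants.
\end{proof}

\appendix

\section{The localization formula}\label{sec:appendix}

We prove Proposition \ref{prop:localization}, following \cite{Gi01,CGT}.

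\subsection{Standard facts}

Let $\phi_\alpha$ and $\phi^\alpha$ be dual bases of $\cH$. Double brackets denote genus zero descendant invariants, either of $W$ at $\tau=0$ or of the twisted theory of $Z$ at $\tau$. Define
\[
M(z)a=a+\sum_\alpha\Big\langle\!\!\Big\langle a,\frac{\phi_\alpha}{-z-\psi}\Big\rangle\!\!\Big\rangle\phi^\alpha,\qquad S=M^{-1},
\]
and write $M_W,S_W$ and $M_\tau,S_\tau$ for the two cases. The coefficients of $M_W$ in $y$ are rational functions of $z$, which we expand at $z=0$. Those of $M_\tau$ and $S_\tau$ are polynomials in $z^{-1}$. We write $[\,\cdot\,]_+$ for the part with nonnegative powers. We use the following facts from \cite{Gi04} and \cite[Appendix~2]{CG}.

\begin{enumerate}[label=(S\arabic*)]
\item The operator $S$ is symplectic, and $z\partial_iS=(A_i+\partial_i\tau)*S-S\circ(A_i\cup)$.
\item We have $-zM(z)\one=-z\one+\tau+\sum_\alpha\langle\!\langle\frac{\phi_\alpha}{-z-\psi}\rangle\!\rangle\phi^\alpha$, and
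\[
\sum_{\alpha,\alpha'}\Big\langle\!\!\Big\langle\frac{\phi_\alpha}{-z-\psi},\frac{\phi_{\alpha'}}{-w-\psi}\Big\rangle\!\!\Big\rangle\phi^\alpha\otimes\phi^{\alpha'}=\frac{\eta^{-1}-(M(z)\otimes M(w))\eta^{-1}}{z+w}.
\]
We call the latter expression $\Pi$ in the case of $W$.
\item If $t(z)=O(y)$ is even, the tangent space to the twisted Lagrangian cone of $Z$ at the point over $t(z)-z\one$ is $M_\tau\cH[[z,y]]$ for an even $\tau=O(y)$.
\item In a stable invariant of $Z$ at $\tau$, the descendant insertions $b_i(\psi)$ may be replaced by the ancestor insertions $[S_\tau b_i]_+(\bar\psi)$. This remains true in the presence of a class pulled back from the moduli space of stable curves.
\end{enumerate}

\subsection{Proof of Proposition \ref{prop:localization}}

We use virtual localization \cite{GP}. Call a component of a $T$-fixed stable map \emph{moving} if it does not map into $Z$. A moving component is rational with at most two special points, and $\psi$ has nonzero weight at these points. At a marking on any other component, $\psi$ is nilpotent. So the part $[\,\cdot\,]_+$ of an invariant with an insertion $\phi_\alpha/(-z-\psi)$ is the contribution of those fixed loci on which that marking lies on a moving component. Define the tail, leg and edge series by
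\[
t(z)-z\one=[-zM_W(z)\one]_+,\qquad\mathsf L(z)a=[M_W(z)a]_+,\qquad\mathsf E=[\Pi]_{++}.
\]
A node joining a moving component to a component in $Z$ contributes $\eta^{-1}/(-\psi-\psi')$. So these series, evaluated at $\psi$, give the total contributions of the genus zero trees that are attached to curves in $Z$ through moving components. Tails have no marking, legs carry one marking, and edges are attached at two points. The constant term of $\mathsf L$ accounts for a marking that lies on the curve in $Z$ itself.

Consider the polar part of $M_W(z)a$. On the fixed loci that contribute to it, the second marking lies on a maximal connected subcurve mapping to $Z$. This subcurve carries one leg and any number of tails. Hence
\[
M_W(z)a=\mathsf L(z)a+\sum_{k,\alpha}\frac1{k!}\Big\langle\mathsf L(\psi)a,\ t(\psi)^{\otimes k},\ \frac{\phi_\alpha}{-z-\psi}\Big\rangle^Z_{0,k+2}\phi^\alpha .
\]
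The right side is a tangent vector to the cone of $Z$ at the point over $t(z)-z\one$. Take $\tau$ as in (S3). Then $\Psi=S_\tau M_W$ is a power series in $z$. It is even and equal to $\id$ modulo $y$. By (S1) it is symplectic and satisfies \eqref{eq:intertwine}.

Now let $2g-2+n>0$. In a fixed stable map, consider the maximal connected subcurves that map to $Z$ and are not contracted by stabilization of the domain. Stabilization contracts every moving component, so the rest of the curve is a union of tails, legs and edges. Thus $c^W_{g,n}$ is a sum over stable graphs. Its vertices are twisted descendant invariants of $Z$, with $\mathsf L$ on the legs, $\mathsf E$ on the edges, and any number of insertions $t(\psi)$. The classes $\bar\psi_i$ are pulled back from the spaces $\Mbar_{g_v,n_v}$.

Write $t=\tau+(t-\tau)$ and apply (S4) at each vertex. Since $S_\tau$ has no positive powers of $z$, we have $[S_\tau[b]_+]_+=[S_\tau b]_+$. So the legs become $\Psi(z)a$. The tails become
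\[
[S_\tau(t-z\one)]_++[S_\tau(z\one-\tau)]_+=-z\Psi(z)\one+z\one=\mathsf T.
\]
For the edges, write
\[
(S_\tau(z)\otimes S_\tau(w))\Pi=\frac{(S_\tau(z)\otimes S_\tau(w))\eta^{-1}-\eta^{-1}}{z+w}+\frac{\eta^{-1}-(\Psi(z)\otimes\Psi(w))\eta^{-1}}{z+w}.
\]
The first summand has only negative powers of $z$ and $w$, and the second is a power series. So the edges become those of \eqref{eq:givental}.

Finally, $\mathsf T$ is divisible by $z$. Against these insertions, the classes $\bar\psi_i$ pulled back from $\Mbar_{g_v,n_v}$ agree with those of $\Mbar_{g_v,n_v+k}$. This gives $c^W=\Psi^*c^{Z,\tau}$. \qed

\end{document}
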